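\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}

\begin{document}

\title[A stable converse to Gromov's theorem]{A stable converse to Gromov's theorem and the fundamental groups of Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gromov proved that a closed Lagrangian submanifold of $\C^n$ has positive first Betti number. We show that for orientable manifolds of dimension $n\geq4$ with a connected summand $S^2\times S^{n-2}$ this is the only obstruction to a Lagrangian embedding beyond those of differential topology. The Maslov class and the Liouville class can be prescribed, as long as the second is not a multiple of the first.

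As a consequence we determine the fundamental groups of closed Lagrangian submanifolds of $\C^n$ for $n\geq5$: they are exactly the finitely presented groups which surject onto $\Z$. The same method gives an existence theorem for simply connected, displaceable Lagrangian submanifolds in small non-monotone deformations of $S^2\times S^2\times\C^{n-2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Main results}\label{sec:main}

Throughout, $L$ and $M$ are closed, connected manifolds of dimension $n$. We equip $\C^n$ with $\om=d\lambda$, where $\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. A Lagrangian embedding $L\to\C^n$ has a \emph{Maslov class} $\mu\in\HH^1(L;\Z)$, which is even if $L$ is orientable, and a \emph{Liouville class} $a=[\lambda|_L]\in\HH^1(L;\R)$.

\begin{Thm}\label{thm:main}
Let $n\geq4$ and let $L=M\#(S^2\times S^{n-2})$ be orientable. Then $L$ admits a Lagrangian embedding into $\C^n$ if and only if it admits a totally real embedding into $\C^n$ and $\HH^1(L;\R)\neq0$. In this case every pair
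\[
(\mu,a)\in 2\,\HH^1(L;\Z)\times\HH^1(L;\R)\qquad\text{with}\qquad a\notin\R\mu
\]
consists of the Maslov class and the Liouville class of a Lagrangian embedding.
\end{Thm}

\begin{Thm}\label{thm:groups}
Let $n\geq5$. A group $G$ is the fundamental group of a closed Lagrangian submanifold of $\C^n$ if and only if $G$ is finitely presented and surjects onto $\Z$. The submanifold can be chosen orientable and with vanishing Maslov class.
\end{Thm}

In both statements necessity follows from Gromov's theorem \cite{Gro85} that $a\neq0$. The existence of a totally real embedding is a question of homotopy theory, see \cite{Gro86,Aud88}. By Darboux's theorem all our examples occur as displaceable Lagrangian submanifolds in every symplectic manifold of dimension $2n$.

Holomorphic curves have produced many obstructions since Gromov's. For monotone Lagrangian submanifolds Floer homology relates the minimal Maslov number to the homology of $L$, by work of Oh \cite{Oh96} and Albers \cite{Alb08}, and to the fundamental group, by work of Damian \cite{Dam15}. Without monotonicity, Viterbo and Eliashberg excluded negatively curved manifolds for $n\geq3$ \cite[theorem 1.7.5]{EGH00}, Fukaya and Irie restricted aspherical spin manifolds \cite{Fuk06,Iri20}, and Cieliebak and Mohnke proved Audin's conjecture on tori \cite{CM18}. Recently Li showed that $\mu\neq0$ if $L$ is spin and $\pi_2(L)=0$ \cite{Li26a}, and that non-trivial connected sums of even-dimensional aspherical spin manifolds do not embed \cite{Li26b}. Theorem \ref{thm:main} says that a single, simply connected summand disposes of all such obstructions outside the case $a\in\R\mu$.

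The known general constructions put special demands on the fundamental group. The product of an immersed with an embedded Lagrangian submanifold embeds \cite{ALP94}, which realizes groups $G\times\Z$. Polterovich's surgery \cite{Pol91} removes the double points of a Lagrangian immersion at the cost of one $1$-handle, and hence one free factor $\Z$, for each of them. The work closest to ours is that of Ekholm, Eliashberg, Murphy and Smith \cite{EEMS13}. They reduced the number of double points essentially to the topological minimum, and proved for instance that $M\#(S^1\times S^2)$ embeds into $\C^3$ for every orientable $3$-manifold $M$. Our construction adds no $1$-handle. It works with a loop which is already present in $M$.

Theorem \ref{thm:main} follows from a statement which also covers non-orientable manifolds and other summands.

\begin{Def}
A \emph{formal Lagrangian embedding} of $L$ is a fibrewise injective linear map $F:TL\to\C^n$ with Lagrangian images which is homotopic, through fibrewise injective linear maps, to the differential of an embedding $L\to\C^n$. Its Maslov class is the class of the phase of $\det^2F$, a map $L\to S^1$.
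\end{Def}

\begin{Thm}\label{thm:general}
Let $2\leq k\leq n-2$ and $L=M\#(S^k\times S^{n-k})$. Let $F$ be a formal Lagrangian embedding of $L$ with Maslov class $\mu$, and let $a\in\HH^1(L;\R)$. Assume that there is a class $\gamma\in\HH_1(L;\Z)$ with
\[
a(\gamma)>0\qquad\text{and}\qquad\mu(\gamma)=2-k\;.
\]
Then $L$ admits a Lagrangian embedding into $\C^n$ with Maslov class $\mu$ and Liouville class $a$.
\end{Thm}

The positive area can also be supplied by a sphere in the ambient manifold. Then no assumption on $\HH^1(L)$ is needed. We write $S^2(A)$ for the sphere of area $A$.

\begin{Thm}\label{thm:simply_connected}
Let $n\geq4$ and let $L=M\#(S^2\times S^{n-2})$ admit a formal Lagrangian embedding. Then for all sufficiently small $\eps>0$ there is a Lagrangian embedding of $L$ into $S^2(1+\eps)\times S^2(1)\times\C^{n-2}$.
\end{Thm}

\begin{Rmk}
The following picture motivates the construction but is not used in the proofs. Our Lagrangian submanifolds bound a family of small holomorphic disks of Maslov index $2-k\leq0$. Such disks are what the index arguments in \cite{Oh96,Alb08} exclude by means of monotonicity. Their boundaries are parallel to $\gamma$ and sweep out a submanifold $Z\subset L$ of codimension $k$. The summand $S^k\times S^{n-k}$ provides a sphere which meets $Z$ exactly once, and this makes the complement of the disks flexible.
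\end{Rmk}

\begin{Rmk}
The deep input is the $h$-principle for Lagrangian caps of Eliashberg and Murphy \cite{EM13}. The strategy of closing up a cap by a non-exact filling of a loose Legendrian is taken from \cite{EEMS13}. For $k=2$ the cone in section \ref{sec:cone} and its smoothing are those of Harvey and Lawson \cite{HL82}, and for general $k$ they are instances of Mironov's construction \cite{Mir04}. Dimitroglou Rizell and Golovko \cite{DRG23} found an exact Lagrangian cobordism between the link of the Harvey--Lawson cone and the loose $2$-sphere. Proposition \ref{prop:model} is a version of their result for a family of cones, in which the surgery is performed in only one member of the family. It uses spinning and Legendrian ambient surgery \cite{EES05,Gol14,DR16}. We give the required constructions in full.
\end{Rmk}

\begin{Rmk}
Theorem \ref{thm:general} never produces a monotone embedding, in accordance with corollary \ref{cor:invariants} below. We make no claim in dimension $3$.
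\end{Rmk}

\section{Applications}\label{sec:applications}

In this section we assume theorems \ref{thm:general} and \ref{thm:simply_connected}, and we use the Whitney index $I$ and the other background material from section \ref{sec:background}.

\begin{proof}[Proof of theorem \ref{thm:main}]
A Lagrangian embedding is totally real and has $a\neq0$ by \cite{Gro85}. Conversely, a totally real embedding gives a formal Lagrangian embedding. By lemma \ref{lemma:twist}(2) its Maslov class can be changed to any even class $\mu$. If $a\notin\R\mu$, then $a$ does not vanish on the kernel of $\mu:\HH_1(L;\Z)\to\Z$, and theorem \ref{thm:general} applies with $k=2$. If $\HH^1(L;\R)\neq0$ such pairs exist, for instance with $\mu=0$.
\end{proof}

Note that the proof only needs a formal Lagrangian embedding. Here is a simple source of these.

\begin{Lemma}\label{lemma:gauss}
If $L$ bounds a compact domain $V\subset\R^{n+1}$ with $\chi(V)=0$, then $L$ admits a formal Lagrangian embedding.
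\end{Lemma}

\begin{proof}
By Hopf's theorems the Gauss map $L\to S^n$ has degree $\chi(V)=0$ and is null-homotopic. A null-homotopy rotates the tangent spaces of $L$ into one fixed hyperplane. Embed $\R^{n+1}$ linearly into $\C^n$ so that this hyperplane becomes $\R^n$.
\end{proof}

\begin{Cor}\label{cor:stable}
Let $M$ be orientable of dimension $n\geq5$, with $TM\otimes\C$ trivial and $\HH^1(M;\R)\neq0$. Then for suitable $i\geq1$ and $j\geq0$ the manifold
\[
L=M\;\#\;i\,(S^2\times S^{n-2})\;\#\;j\,(S^3\times S^{n-3})
\]
admits a Lagrangian embedding into $\C^n$ with vanishing Maslov class.
\end{Cor}

\begin{proof}
By theorem \ref{thm:GL} all summands admit Lagrangian immersions. Two Lagrangian immersions $f_1,f_2$ can be moved so that they meet transversally in a non-empty set, which then has an even number of points. Surgery \cite{Pol91} at one of these points gives a Lagrangian immersion of the connected sum with Whitney index $I(f_1)+I(f_2)+1$ modulo $2$. In particular $L$ admits a Lagrangian immersion, and it suffices to arrange $I=0$.

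If $n$ is odd, then $S^2\times S^{n-2}=\partial(D^3\times S^{n-2})$ has a Lagrangian immersion with $I=0$ by lemma \ref{lemma:gauss}. Each such summand changes $I\in\Z/2$, so $j=0$ and one of $i=1,2$ will do. If $n$ is even, then $\chi=\pm2I$ for Lagrangian immersions, so $\chi(M)$ is even. Choose $i,j$ with $\chi(L)=\chi(M)+2i-2j=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:groups}]
Necessity is Gromov's theorem. Given $G$, embed a finite $2$-complex with fundamental group $G$ into $\R^{n+1}$, and let $M$ be the boundary of a regular neighborhood. Then $\pi_1(M)=G$, since the complex has codimension at least $3$. The bundle $TM\otimes\C$ is pulled back from $TS^n\otimes\C$ and hence trivial. Now apply corollary \ref{cor:stable}. The added summands are simply connected because $n\geq5$.
\end{proof}

Thus, for example, orientable surface groups of higher genus and all cocompact hyperbolic lattices with positive first Betti number occur.

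\begin{Cor}
A closed, orientable $4$-manifold with a connected summand $S^2\times S^2$ admits a Lagrangian embedding into $\C^4$ if and only if its Euler characteristic and its signature vanish.
\end{Cor}

\begin{proof}
The bundle $TL\otimes\C$ has $c_1=0$ and $c_2=-p_1(L)$, so it is trivial exactly if the signature vanishes. A Lagrangian immersion has $I=0$ exactly if $\chi(L)=0$, and this forces $\HH^1(L;\R)\neq0$.
\end{proof}

For large Maslov numbers theorem \ref{thm:main} and Floer theory together determine the possible invariants completely.

\begin{Cor}\label{cor:invariants}
Let $n\geq4$ and let $L=M\#(S^2\times S^{n-2})$ be orientable and admit a totally real embedding into $\C^n$. Let $\mu\in2\,\HH^1(L;\Z)$ be zero or have divisibility $N\geq n$. Then $(\mu,a)$ is realized by a Lagrangian embedding into $\C^n$ if and only if $a\notin\R\mu$.
\end{Cor}

\begin{proof}
We have to exclude $a=c\mu$. Gromov's theorem excludes $a=0$, so assume $\mu\neq0$ and $c\neq0$. If $c>0$, then $L$ is monotone and displaceable in a large torus $T^{2n}$. By \cite[corollary 2.8]{Alb08} we have $N+K_L\leq n+1$, where $K_L$ is the largest $j\leq n/2$ with $\HH_j(L;\Z/2)\neq0$. Since $K_L\geq2$, this gives $N\leq n-1$.

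Let $c<0$, and let $J$ be a generic compatible almost complex structure which is standard at infinity. Then $L$ bounds a non-constant $J$-holomorphic disk \cite{Gro85}, and hence a somewhere injective one \cite{Laz00}. Its Maslov index is negative, and by the dimension formula it is at least $3-n$. Thus $N\leq n-3$.
\end{proof}

\begin{Cor}
Let $r\geq3$ be odd. The connected sum $L$ of $r$ copies of $S^2\times S^3$ admits a Lagrangian embedding into $S^2(1+\eps)\times S^2(1)\times\C^3$ for all small $\eps>0$, but not for $\eps=0$.
\end{Cor}

\begin{proof}
Write $r=2i+1$. Lemma \ref{lemma:gauss} applies to the boundary connected sum of $i$ copies of $S^2\times D^4$ and $i+1$ copies of $S^3\times D^3$, so theorem \ref{thm:simply_connected} gives the embeddings. For $\eps=0$ an embedding would be monotone and displaceable, with minimal Maslov number $4$. Oh's spectral sequence \cite{Oh96} would start with $\HH^*(L;\Z/2)$, have differentials of degrees $-3,-7,\ldots$, and converge to zero. Then $\HH^2$ could only cancel against $\HH^5$, which forces $r\leq1$.
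\end{proof}

\section{Elements of Lagrangian flexibility}\label{sec:background}

We call a fibrewise injective, real linear bundle map a \emph{monomorphism}. A monomorphism $TL\to\C^n$ is totally real if it induces an isomorphism $TL\otimes\C\to\C^n$. Two such maps differ by a map $L\to\GL_n(\C)$. The Lagrangian frames form a deformation retract of the totally real frames. Hence we may deform totally real monomorphisms into Lagrangian ones, keeping them fixed where they are already Lagrangian.

The \emph{Whitney index} $I(f)$ of an immersion of a connected $n$-manifold into an oriented $2n$-manifold, with finitely many transverse double points, is their algebraic number. It lies in $\Z$ if $n$ is even and the source is orientable, and in $\Z/2$ otherwise. For closed $L$ it depends only on the homotopy class of the monomorphism $df$, by the Smale--Hirsch theorem. For $n\geq3$ an immersion $L\to\C^n$ with $I=0$ is regularly homotopic to an embedding by the Whitney trick.

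\begin{Thm}[Gromov, Lees; see {\cite{Gro86}, \cite[chapter 16]{EM02}}]\label{thm:GL}
Let $(X,d\lambda)$ be an exact symplectic $2n$-manifold and $C$ a compact manifold of dimension at most $n$. Let $F:TC\to TX$ be an isotropic monomorphism which near $\partial C$ is the differential of an exact isotropic immersion. Then $F$ is homotopic, through isotropic monomorphisms and relative to a neighborhood of $\partial C$, to the differential of an exact isotropic immersion.
\end{Thm}

For a contact manifold $(Y,\alpha)$ and a manifold $N$ we give $Y\times T^*N$ the contact form $\alpha-p\,dq$. A contact embedding $\phi$ with $\phi^*\alpha'=h\alpha$ induces the contact embedding
\begin{equation}\label{eqn:product}
(y,q,p)\mapsto(\phi(y),q,h(y)p)
\end{equation}
of the products, and this preserves the zero section.

Let $(U_0,\ell_0)$ be a standard box in $J^1\R$ with a Legendrian arc whose front is a zig-zag. The Lagrangian projection of $\ell_0$ is an arc with one curl. Following Murphy \cite{Mur12}, see also \cite[section 7.7]{CE12}, a connected Legendrian submanifold $\Lambda\subset Y$ of dimension $d\geq2$ is \emph{loose} if $(Y,\Lambda)$ contains as an open subset the product of $(U_0,\ell_0)$ with a sufficiently large box in $(T^*\R^{d-1},\R^{d-1})$. In particular $\Lambda$ is loose if $(Y,\Lambda)$ contains as an open subset the pair
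\begin{equation}\label{eqn:chart}
\big(U_0\times T^*\R^{d-1},\;\ell_0\times\R^{d-1}\big)\;.
\end{equation}

\begin{Thm}[Eliashberg--Murphy {\cite[theorem 2.2]{EM13}}]\label{thm:EM}
Let $X'$ be a simply connected Liouville manifold of dimension $2n\geq8$ with a negative end $(-\infty,0]\times Y$. Let $f_0$ be a proper, exact Lagrangian immersion of a connected manifold into $X'$ with finitely many transverse double points. Assume that outside a compact set $f_0$ parametrizes the negative cylinder over a connected, loose Legendrian submanifold of $Y$, and that $I(f_0)=0$. Then there is a compactly supported homotopy through exact Lagrangian immersions from $f_0$ to an embedding.
\end{Thm}

We will need to modify formal data without changing the Whitney index.

\begin{Lemma}\label{lemma:twist}
Let $n\geq4$, let $F:TL\to\C^n$ be a monomorphism, and let $\Theta:L\to\GL_n(\C)$. Then $\Theta F$ and $F$ are homotopic through monomorphisms in each of the following cases.
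\begin{enumerate}
\item $\Theta$ is the identity outside a tubular neighborhood $N\times D^j$ of a closed submanifold $N$ of codimension $1\leq j\leq n-1$, on $N\times D^j$ it depends only on the second factor, and $TL|_N$ is trivial.
\item $\Theta=\mathrm{diag}(\phi,1,\ldots,1)$ for a map $\phi:L\to S^1$.
\end{enumerate}
If $F$ is Lagrangian, then in case (2) the Maslov class changes by $2[\phi]$.
\end{Lemma}

\begin{proof}
The Stiefel manifold $V_{2n,n}$ of $n$-frames in $\R^{2n}$ is $(n-1)$-connected, and we are free to replace $F$ by a homotopic monomorphism.

(1) We may assume that $F$ is constant over $N\times D^j$ with respect to a trivialization of $TL$. Over this set $\Theta F$ is then given by an element of $\pi_j(V_{2n,n})=0$.

(2) We may assume that $\phi=1$ outside a collar of a closed, two-sided hypersurface $N$. By Whitney's theorem $N$ immerses into $\R^{2n-3}$, so there is a monomorphism from $TL|_N=TN\oplus\R$ into $\{0\}\times\C^{n-1}$. Any two monomorphisms $TL|_N\to\C^n$ are homotopic. Hence we may assume that $F$ takes values in $\{0\}\times\C^{n-1}$ over the collar, and then $\Theta F=F$.
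\end{proof}

\section{The local model}\label{sec:model}

We fix $k\geq2$ and $m=n-k-1\geq1$, and we set $K:=S^m$.

\subsection{The cone and its smoothing}\label{sec:cone}

Let
\[
E:=(\R\times\R^k)\big/\big((\theta,x)\sim(\theta+\pi,-x)\big)\;.
\]
This is a vector bundle over the circle, orientable exactly if $k$ is even. For $\eps\geq0$ we define
\begin{equation}\label{eqn:j}
j_\eps:E\to\C\times\C^k,\qquad j_\eps(\theta,x)=\Big(\sqrt{\eps+|x|^2/2}\;e^{2i\theta},\;e^{-i\theta}x\Big)\;.
\end{equation}
We compute
\begin{equation}\label{eqn:period}
j_\eps^*\lambda=\big(\eps+|x|^2/2\big)\,d\theta-\big(|x|^2/2\big)\,d\theta=\eps\,d\theta\;.
\end{equation}
Where it is non-zero, the first coordinate determines $\theta$ modulo $\pi$. Hence $j_\eps$ is a Lagrangian embedding for $\eps>0$. The map $j_0$ collapses the zero section and embeds its complement as the cone over a connected Legendrian submanifold $\Lambda_0\subset S^{2k+1}$.

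Let $Z\cong K\times S^1$ be the zero section of $K\times E$. Let $P$ be the plumbing, at one point, of the disk bundle of $K\times E$ with $S^k\times D^{n-k}$. Equivalently, $P$ is obtained from the disk bundle by attaching a $k$-handle with the product framing to the boundary of one fibre. This fibre and the core of the handle form a sphere $S$, and $P$ deformation retracts onto $Z\vee S$.

We consider the Liouville manifold $\widehat W:=T^*K\times\C^{k+1}$ with the Liouville form $-p_y\,dy+\lambda$. Its backward Liouville flow contracts it to $K=K\times\{0\}$.

\begin{Prop}\label{prop:model}
Every neighborhood of $K$ in $\widehat W$ contains a Liouville domain $W$, with $W\setminus K\cong(-\infty,0]\times\partial W$, for which there is a proper, exact Lagrangian embedding $e_0:P\setminus Z\to W\setminus K$ with the following properties.
\begin{enumerate}
\item Near $Z$ we have $e_0=\id_K\times j_0$.
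\item Near $\partial P=e_0^{-1}(\partial W)$ the image is tangent to the Liouville vector field, and $e_0(\partial P)$ is a connected, loose Legendrian submanifold of $\partial W$.
\end{enumerate}
\end{Prop}

The proof occupies the rest of this section.

\subsection{Spinning}\label{sec:spinning}

We use coordinates $(q,p,\zeta)$ and the contact form $d\zeta-p\,dq$ on $J^1\R$ and on $J^1\R^k$. We call a Legendrian knot $\ell\subset J^1\R$ \emph{symmetric} if it is invariant under $(q,p,\zeta)\mapsto(-q,-p,\zeta)$. Its \emph{spin} is
\[
\Sigma(\ell):=\big\{(q\nu,p\nu,\zeta)\;\big|\;(q,p,\zeta)\in\ell,\ \nu\in S^{k-1}\big\}\subset J^1\R^k\;.
\]
This is an embedded Legendrian submanifold. To see that it is smooth on the $\zeta$-axis, parametrize $\ell$ near such a point by $\tau$, so that $q,p$ are odd and $\zeta$ is even. Then $\tau\nu\in\R^k$ is a smooth coordinate on $\Sigma(\ell)$. An isotopy of symmetric knots spins to a Legendrian isotopy, which extends to a contact isotopy. Polar coordinates identify $J^1(\R^k\setminus0)$ with $J^1(0,\infty)\times T^*S^{k-1}$, and in this open set
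\begin{equation}\label{eqn:polar}
\Sigma(\ell)=\big(\ell\cap\{q>0\}\big)\times S^{k-1}\;.
\end{equation}

In appendix \ref{appendix} we construct a contact embedding $J^1\R^k\to S^{2k+1}$ under which $\Lambda_0$ is the spin of a symmetric knot. The projection of this knot to the $(q,p)$-plane has two transverse double points. It consists of a simple closed curve around the origin, bounding the \emph{central region}, and of two \emph{outer lobes} attached to it from the outside, which are exchanged by the symmetry. It meets the segment $[-1,1]\times\{0\}$ only in the end points, and there perpendicularly. The two end points spin to the sphere $\{\theta=0\}\subset\Lambda_0$.

After a $C^1$-small symmetric deformation of the projection which preserves the condition $\oint p\,dq=0$, and after a translation in $\zeta$, the knot has the front
\begin{equation}\label{eqn:cusp}
\zeta=\pm(q^2-1)^{3/2}
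\end{equation}
near these two points. We call the resulting knot $\ell_-$, and we change the contact embedding by a contact isotopy so that $\Sigma(\ell_-)=\Lambda_0$. Let $A_{\mathrm{out}}$ be the area of each outer lobe. The segment cuts the central region into two symmetric halves. Since $\oint p\,dq=0$, each half also has area $A_{\mathrm{out}}$.

\subsection{The cobordism}\label{sec:cobordism}

The contact embedding induces an embedding of the symplectization
\[
\big((0,\infty)\times J^1(\R^k\times K),\;t\,(d\zeta-p\,dq-p_y\,dy)\big)
\]
into $\widehat W\setminus K$ which preserves the Liouville forms. It maps the cylinder over $\Sigma(\ell_-)\times K$ to the product of $K$ with the cone. We modify this cylinder.

Fix a small $\delta>0$ and a smooth, even function $g:\R\to(0,\infty)$ such that
\[
g(q)\geq q^2-1\ \text{ with equality for }|q|\geq1+\delta,\qquad 0<g'\leq3\ \text{ on }(0,1+\delta],\qquad g''(0)>0\;.
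\]
A regularized maximum of $q^2-1$ and a small multiple of $1+q^2$ will do. Let $\varphi(t)$ be $0$ for $t\leq1$ and $1$ for $t\geq2$, with $\varphi'>0$ in between. Let $\psi:K\to[0,1]$ be a radial bump function around a point $y_0$, which has a non-degenerate maximum $\psi(y_0)=1$ and no other critical point in $\{\psi>0\}$. We set
\[
u(t,y):=\varphi(t)\psi(y),\qquad G(t,q,y):=(1-u)(|q|^2-1)+u\,g(|q|)\;.
\]
Then $\partial_tG\geq0$, and $\partial_qG\neq0$ for $q\neq0$. At a zero of $G$ with $q=0$ we have $u=1/(1+g(0))\in(0,1)$ and hence $du\neq0$. Thus $0$ is a regular value of $G$, and $\{(t,q,y,v)\mid v^2=G\}$ is a smooth manifold. We map it into the symplectization by keeping $(t,q,y)$ and setting
\begin{equation}\label{eqn:cobordism}
p=\tfrac32v\,\partial_qG,\qquad p_y=\tfrac32v\,\partial_yG,\qquad\zeta=v^3+\tfrac32tv\,\partial_tG\;.
\end{equation}
This map is injective because $\zeta$ has the sign of $v$. It is an immersion, also along $\{v=0\}$, because $dG\neq0$ there. The Liouville form pulls back to $d(\frac32t^2v\,\partial_tG)$.

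For $|q|\geq1+\delta$, and also for $t\leq1$, the primitive vanishes and \eqref{eqn:cobordism} is the cylinder over the front $\zeta=\pm(|q|^2-1)^{3/2}$. For $|q|\leq1+\delta$ we have $|p|=O(\sqrt\delta)$. Hence the $(q,p)$-projection of this part lies in a small neighborhood of the disk $\{|q|\leq1,\ p=0\}$, and the only part of $\Sigma(\ell_-)$ over this neighborhood is the spin of \eqref{eqn:cusp}. For small $\delta$ we may therefore replace the part $|q|\leq1+\delta$ of the cylinder over the cusps by \eqref{eqn:cobordism}. We obtain a properly embedded, exact Lagrangian submanifold $Q\subset\widehat W\setminus K$. It agrees with the family of cones for $t\leq1$, and it is the cylinder over a Legendrian submanifold $\Lambda_+\subset J^1(\R^k\times K)$ for $t\geq2$.

\begin{Lemma}\label{lemma:handle}
The cobordism $Q$ consists of one $k$-handle, attached with the product framing to $\{y_0\}\times\{\theta=0\}\subset K\times\Lambda_0$. In particular $\Lambda_+$ is connected.
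\end{Lemma}

\begin{proof}
The critical points of $t|_Q$ are given by $v=0$ and $\partial_qG=\partial_yG=0$. There is exactly one, and it has $q=0$ and $y=y_0$. The Hessian of $t$ there is a positive multiple of that of $v^2-G$ in the variables $(q,y,v)$. It is negative definite in $q$ and positive definite in $(y,v)$. For a metric invariant under $v\mapsto-v$ and under the rotations of $K$ about $y_0$, the descending disk is $\{v=0,\ y=y_0\}$. It ends on the sphere of cusps over $y_0$, which is $\{\theta=0\}$. Its normal bundle is trivialized by $\partial_v$ and $T_{y_0}K$, and on the boundary this is the product framing. Finally, the attaching sphere has codimension $m+1\geq2$ in the connected manifold $K\times\Lambda_0$.
\end{proof}

\subsection{Looseness}\label{sec:loose}

\begin{Lemma}\label{lemma:loose}
The Legendrian submanifold $\Lambda_+\subset J^1(\R^k\times K)$ is loose.
\end{Lemma}

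\begin{proof}
Deform $\psi$, through radial functions without critical values in $(0,1)$, into a function which equals $1$ on an open disk $D\subset K$. This gives a Legendrian isotopy of $\Lambda_+$. After it, the part of $\Lambda_+$ in $J^1\R^k\times T^*D$ is exactly $\Sigma(\ell_+)\times D$. Here $\ell_+$ is the symmetric knot obtained from $\ell_-$ by replacing the two cusps \eqref{eqn:cusp} with the two strands $\zeta=\pm g(q)^{3/2}$, $|q|\leq1+\delta$. By \eqref{eqn:product} it suffices to find a chart \eqref{eqn:chart} for $\Sigma(\ell_+)\subset J^1\R^k$.

The projection of $\ell_+$ has one new double point, at the origin. It is a chain of four lobes: the two outer lobes are unchanged, and the two halves of the central region have become two \emph{inner lobes}. Over $|q|\leq1+\delta$ the lower boundary of the upper half was the graph of $|h_-'|$, where $h_-=\max(q^2-1,0)^{3/2}$. It is now the graph of $|h_+'|$, where $h_+=g^{3/2}$. Both functions are even, non-decreasing in $|q|$, and they agree at $1+\delta$. Hence each inner lobe has area
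\begin{equation}\label{eqn:areas}
A_{\mathrm{in}}=A_{\mathrm{out}}+\int_{-1-\delta}^{1+\delta}\big(|h_-'|-|h_+'|\big)\,dq=A_{\mathrm{out}}+2g(0)^{3/2}>A_{\mathrm{out}}\;.
\end{equation}

On a symmetric chain of four lobes the symmetry reverses the orientation of the curve and preserves $p\,dq$. So every such curve lifts to a closed, symmetric Legendrian curve, whatever the areas are. The difference of the $\zeta$-coordinates is $A_{\mathrm{out}}$ at the outer double points and $|A_{\mathrm{in}}-A_{\mathrm{out}}|$ at the origin. Thus the lift is embedded as long as $A_{\mathrm{in}}\neq A_{\mathrm{out}}$.

By \eqref{eqn:areas} we can shrink the outer lobes as much as we like without violating this condition. We continue until each of them is a tiny standard curl on the boundary of an inner lobe, and we rotate the plane so that one curl lies in $\{q>0\}$. This lifts to an isotopy of symmetric knots from $\ell_+$ to a knot which contains a copy of $(U_0,\ell_0)$ inside $\{q>0\}$. By \eqref{eqn:polar} and \eqref{eqn:product} the spin of this knot contains a chart \eqref{eqn:chart}. Hence so does $\Sigma(\ell_+)$.
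\end{proof}

\begin{proof}[Proof of proposition \ref{prop:model}]
Let $W\subset\widehat W$ be a star-shaped neighborhood of $K$ which contains $Q\cap\{t\leq2\}$ in its interior. The Liouville flow identifies $J^1(\R^k\times K)$ with an open subset of $\partial W$, and $\Lambda_+$ with $Q\cap\partial W$. By lemmas \ref{lemma:handle} and \ref{lemma:loose} the manifold $Q\cap W$ is the image of an embedding $e_0$ as required. The backward Liouville flow preserves the family of cones and shrinks $W$ into any neighborhood of $K$.
\end{proof}

\begin{Rmk}\label{rmk:formal_model}
The model has formal data on all of $P$. In \eqref{eqn:j} replace the square root by a smooth, positive, radially non-decreasing function $\rho(x)$ which equals $|x|/\sqrt2$ outside a small ball. This turns $e_0$ into a smooth embedding $e:P\to W$. The complex determinant of the derivatives in $(\theta,x)$ is
\[
i\,e^{i(2-k)\theta}\,(2\rho+x\cdot\nabla\rho)\neq0\;,
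\]
so $e$ is totally real. We deform $de$, near $Z$ only, into a Lagrangian monomorphism $F_P:TP\to TW$. The circles $\{y\}\times S^1\subset Z$ bound disks in $W\cap(\{y\}\times\C^{k+1})$, and by the last formula $F_P$ has Maslov index $2-k$ on them.
\end{Rmk}

\section{Construction of the embeddings}\label{sec:construction}

We prove theorems \ref{thm:general} and \ref{thm:simply_connected} simultaneously. Let $F$ be the given formal Lagrangian embedding and $\mu$ its Maslov class. We distinguish two settings.

\smallskip\noindent
\textbf{(A)}\quad For theorem \ref{thm:general} let $X=B=\C^n$ and $\eta=0$. We represent $\gamma\in\HH_1(L)=\HH_1(M)$ by an embedded loop in $M$. Since dilations rescale the Liouville class, we may assume $a(\gamma)=\pi$, and it suffices to realize $\eps a$ for some $\eps>0$.

\smallskip\noindent
\textbf{(B)}\quad For theorem \ref{thm:simply_connected} let $k=2$ and $X=T^*S^2\times\C^{n-2}$. Let $B\subset X$ be a Darboux ball, $\eta$ a closed, non-exact $2$-form on $X$ which vanishes on $B$, and $\gamma$ a contractible embedded loop in $M$.

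\smallskip
In both settings $(X,\om=d\lambda)$ is a simply connected Liouville manifold and $\mu(\gamma)=2-k$. We fix a symplectic trivialization of $TX$. A monomorphism $TL\to TX$ is then a pair of a map $L\to X$ and a monomorphism $TL\to\C^n$. The construction has four steps.

\begin{enumerate}
\item We find $P$ inside $L$, with the circles of $Z$ parallel to $\gamma$.
\item We embed $W$ into $B$ and make the formal data agree with the model on $P$.
\item We extend the model to an exact Lagrangian embedding of $L\setminus Z$.
\item We replace the cones $j_0$ by $j_\eps$ and let the rest of $L$ follow. The result is Lagrangian for $\om+\eps\eta$.
\end{enumerate}

\subsection{The plumbing}\label{sec:plumbing}

The normal bundle of $\gamma$ in $M$ splits as $\R^{m+1}\oplus\xi$, where $\xi$ has rank $k-1\geq1$. Since $\mu\equiv w_1$ modulo $2$, the bundle $\xi$ is orientable exactly if $k$ is even. Hence $\R\oplus\xi\cong E$. The boundary $Z_0\cong K\times S^1$ of a small disk bundle in $\R^{m+1}$ is therefore a submanifold of $M$ with tubular neighborhood $K\times E$.

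We form $L$ as the connected sum of pairs
\[
(L,Z):=(M,Z_0)\;\#\;\big(S^k\times S^{n-k},\;\{s_1\}\times S^{n-k}\big)
\]
at a point of $Z_0$ and at a point $(s_1,s_2)$. This does not change the submanifold or its normal bundle, so $Z$ has the tubular neighborhood $K\times E$. For $s_2'\neq s_2$ the sphere $S:=S^k\times\{s_2'\}$ has trivial normal bundle and meets $Z$ transversally in one point. Thus a regular neighborhood of $Z\cup S$ is a copy of $P$. The circles of $Z$ are homotopic to $\gamma$, and the spheres $K\times\{\theta\}$ are contractible in $L$.

Both $Z$ and $S$ have codimension at least $2$. Hence $C:=L\setminus\mathrm{int}\,P$ is connected and $\pi_1(C)\to\pi_1(L)$ is onto. In particular $C$ is orientable if and only if $L$ is.

Next we choose a null-homotopic map $f:L\to X$, which sends $P$ to a point of $B$, and a $1$-form $\alpha$ on $L$ such that
\begin{equation}\label{eqn:alpha}
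d\alpha=-f^*\eta,\qquad\alpha=d\theta\ \text{ near }Z\;.
\end{equation}
In setting (A) let $f$ be constant and let $\alpha$ be closed and represent $a$. This is possible because $a|_Z=[d\theta]$. In setting (B) extend the function $e^{2i\theta}$ from a neighborhood of $Z$ to a map $P\to\partial D^2$, and further to a smooth map $w:L\to D^2$. Choose $\sigma:D^2\to X$, constant near $\partial D^2$ with value in $B$, such that $\int\sigma^*\eta<0$. After multiplying $\eta$ by a positive constant this integral is $-\pi$. Then $-\sigma^*\eta=d\alpha_0$, where $\alpha_0$ is half the angular form near $\partial D^2$. We set $f:=\sigma\circ w$ and $\alpha:=w^*\alpha_0$.

Below we will deform $f$ through maps which send a neighborhood of $Z$ into $B$. Since $\eta$ vanishes on $B$, the homotopy formula provides a form $\alpha$ satisfying \eqref{eqn:alpha} for each of these maps. In setting (A) the form $\alpha$ does not change.

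\subsection{The formal data}\label{sec:formal}

Over a sphere $K\times\{\theta\}\subset Z$ we have the two Lagrangian monomorphisms $F_P$ and $F$, with values in $T\widehat W$ and $\C^n$. There is a symplectic isomorphism between the target bundles which carries the first to the second. It determines a homotopy class of symplectic trivializations of $T\widehat W|_K$.

By theorem \ref{thm:GL} the restriction of this trivialization to $TK$ is homotopic to the differential of an exact isotropic immersion $K\to B$. Since $m<n$, we may assume that the immersion is an embedding. We extend the homotopy to a homotopy of symplectic trivializations. The isotropic neighborhood theorem then gives a symplectic embedding $\Phi$ of a neighborhood of $K\subset\widehat W$ into $B$ whose differential lies in the given class. It is exact because it is exact on $K$. We take $W$ inside this neighborhood and suppress $\Phi$ from the notation. After adding the differential of a compactly supported function to $\lambda$, we may assume that $\lambda$ is the Liouville form of $\widehat W$ near $W$.

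Now $F_P=\Delta\cdot F|_P$ for a map $\Delta:P\to\GL_n(\C)$. On $K\times\{\theta\}$ it is null-homotopic by the choice of $\Phi$. On the circles of $Z$ it is null-homotopic because both Maslov indices are $2-k$, see remark \ref{rmk:formal_model}. Hence $\Delta$ is null-homotopic on the part of $Z$ which lies in $M$, since this part retracts onto $K\vee S^1$.

Let $c:L\to S^k\times S^{n-k}$ be the map which collapses the summand $M$. We conclude that $\Delta|_{Z\cup S}$ is homotopic to $\Delta_0\circ c$ for a map $\Delta_0$ defined on the wedge $(\{s_1\}\times S^{n-k})\cup(S^k\times\{s_2'\})$. We may assume that $\Delta_0(s_1,s_2')$ is the identity. Then
\[
\Delta_0(z_1,z_2):=\Delta_0(z_1,s_2')\cdot\Delta_0(s_1,z_2)
\]
extends $\Delta_0$ to $S^k\times S^{n-k}$, and $\Theta:=\Delta_0\circ c$ is a map on $L$ whose restriction to $P$ is homotopic to $\Delta$. Up to homotopy each of the two factors of $\Theta$ is of the type in lemma \ref{lemma:twist}(1), where $N$ is a sphere $\{\mathrm{pt}\}\times S^{n-k}$ or $S^k\times\{\mathrm{pt}\}$. Thus $\Theta F$ is homotopic to $F$ through monomorphisms. Its Maslov class is still $\mu$, because $S^k\times S^{n-k}$ is simply connected.

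We replace $F$ by $\Theta F$. After a homotopy through totally real monomorphisms, and a homotopy of $f$ which keeps $f(P)$ in $B$, we have achieved the following.
\begin{itemize}
\item $(f,F)$ is a Lagrangian monomorphism $TL\to TX$ with Maslov class $\mu$.
\item It is homotopic through monomorphisms to the differential of an embedding into $B$.
\item It equals $(e,F_P)$ on $P$. On a collar of $\partial P$ it is the differential of the Liouville cylinder over $\Lambda_+=e(\partial P)$.
\end{itemize}

\subsection{The singular embedding}\label{sec:singular}

By theorem \ref{thm:GL} we can deform $(f,F)|_C$, relative to a neighborhood of $\partial C$, into an exact Lagrangian immersion. We extend it by the cylinder $(-\infty,0]\times\Lambda_+\subset W\setminus K$. Since $n+m<2n$, after a small exact perturbation it misses $K$ and has only transverse double points. We obtain a proper, exact Lagrangian immersion $f_0$, with finitely many double points, into
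\[
X':=X\setminus K\;.
\]
This is a Liouville manifold with negative end $W\setminus K$. It is simply connected, since $K$ has codimension at least $3$.

We claim that $I(f_0)=0$. Let $\Psi_T$ be the time $-T$ Liouville flow of $W$. For $T\geq0$ remove the part of the cylindrical end which lies in $\Psi_T(W)$, and insert the embedding $\Psi_T\circ e$ of $P$. This gives a regular homotopy of immersions $f^T:L\to X$. The differential of $f^0$ is homotopic to $(f,F)$, so $I(f^T)=0$. For large $T$ the compact set $f_0(C)$ misses $\Psi_T(W)$, and then $f^T$ and $f_0$ have the same double points. The two indices lie in the same group, since $C$ is orientable exactly if $L$ is. This proves the claim.

By proposition \ref{prop:model}(2) and theorem \ref{thm:EM} we can deform $f_0$, with compact support, into an exact Lagrangian embedding $f_1$. For large $T$ the image of $f_1$ meets $\Psi_T(W)$ only in the cylinder over $\Lambda_+$, and this part is not moved by the deformation. We replace it by $\Psi_T\circ e_0$. The two pieces are exact and are glued along the connected manifold $\Lambda_+$. Hence we obtain a map
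\[
\iota:L\to X
\]
which restricts to an exact Lagrangian embedding $L\setminus Z\to X\setminus K$ and which, after rescaling $x$, equals $\id_K\times j_0$ near $Z$. Its Maslov class on loops in $C$ is $\mu$. It is homotopic to $f$ through maps sending a neighborhood of $Z$ into $B$. So there is a form $\alpha$ satisfying \eqref{eqn:alpha} with $\iota$ in place of $f$.

\subsection{The smoothing}\label{sec:smoothing}

Choose $b>0$ so small that $\iota=\id_K\times j_0$ and $\alpha=d\theta$ on $\{|x|\leq4b\}\subset K\times E$. Let $L':=L\setminus\{|x|<b\}$. We identify a Weinstein neighborhood of $\iota(L')$ with a neighborhood of the zero section in $T^*L'$, with projection $\mathrm{pr}$. We choose the sign so that $\lambda$ and the tautological form differ by a closed form. This closed form is exact, because $\iota|_{L'}$ is. So the graph of a closed $1$-form $\beta$ has Liouville class $[\beta]$.

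The closed form $\eta+\mathrm{pr}^*d\alpha$ pulls back to zero on the zero section, and it vanishes over the collar $\{b\leq|x|\leq4b\}$. Fibrewise integration gives a primitive $\vartheta_0$ which vanishes over the collar. Then $\vartheta:=\vartheta_0-\mathrm{pr}^*\alpha$ is a primitive of $\eta$. Define vector fields $V_\eps$ by
\[
i_{V_\eps}(\om+\eps\eta)=-\vartheta\;.
\]
For small $\eps$ their flow $\phi_\eps$ is defined near the zero section, and $\phi_\eps^*(\om+\eps\eta)=\om$. Thus $\phi_\eps(L')$ is Lagrangian for $\om+\eps\eta$. Over the collar it is the graph of $\eps\,d\theta$. In setting (A) it is the graph of $\eps\alpha$ everywhere.

Away from $Z$ the maps $\id_K\times j_\eps$ converge smoothly to $\iota$. Hence over $\{2b\leq|x|\leq3b\}$ the image of $\id_K\times j_\eps$ is the graph of a closed form $\beta_\eps$, and $\beta_\eps\to0$ in $C^\infty$. By \eqref{eqn:period} we have $[\beta_\eps]=\eps[d\theta]$. Therefore
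\[
\beta_\eps=\eps\,d\theta+dh_\eps\qquad\text{with }h_\eps\to0\text{ in }C^\infty\;.
\]
Let $\tau(|x|)$ be a cut-off function which is $1$ near $2b$ and $0$ near $3b$. The graph of $\eps\,d\theta+d(\tau h_\eps)$ joins the inner piece of $\id_K\times j_\eps$ to the part of $\phi_\eps(L')$ outside $\{|x|<3b\}$. Since $\eta$ vanishes on $B$, we obtain an immersion $\iota_\eps:L\to X$ which is Lagrangian for $\om+\eps\eta$.

On a fixed neighborhood of $Z$ the map $\iota_\eps$ is the embedding $\id_K\times j_\eps$. As $\eps\to0$ it converges to $\iota$ uniformly on $L$, and smoothly on compact subsets of $L\setminus Z$. The map $\iota$ embeds $L\setminus Z$ into the complement of $\iota(Z)=K$. It follows that $\iota_\eps$ is an embedding for all small $\eps>0$.

\begin{proof}[Proof of theorem \ref{thm:general}]
In setting (A) the Lagrangian embedding $\iota_\eps:L\to\C^n$ has Liouville class $\eps a$ and Maslov class $\mu$ on loops in $C$. These loops generate $\HH_1(L)$.
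\end{proof}

\begin{proof}[Proof of theorem \ref{thm:simply_connected}]
Let $\om_0$ be the symplectic form of $S^2(1)\times S^2(1)\times\C^{n-2}$, and let $\sigma_1$ be the pull-back of the area form of the first factor. A Weinstein neighborhood of the antidiagonal identifies a neighborhood of $S^2\times\{0\}\subset X$ with an open subset of this manifold. The form $\sigma_1$ is not exact there. In setting (B) we choose $[\eta]$ to be a positive multiple of its class.

All $\iota_\eps(L)$ lie in a fixed compact set. A relatively compact neighborhood $X_0$ of this set is mapped by the backward Liouville flow into the Weinstein neighborhood. We obtain an embedding $\Xi$ of $X_0$ with
\[
\Xi^*\om_0=r\,\om,\qquad\Xi^*\sigma_1=r'(\eta+d\vartheta')
\]
for constants $r,r'>0$ and a $1$-form $\vartheta'$. By Moser's argument an isotopy of size $O(\eps)$ moves $\iota_\eps(L)$ to a submanifold of $X_0$ which is Lagrangian for $\om+\eps(\eta+d\vartheta')$. Its image under $\Xi$ is Lagrangian for $\om_0+(r\eps/r')\,\sigma_1$.
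\end{proof}

\appendix
\section{The profile of the link}\label{appendix}

We verify the description of $\Lambda_0$ used in section \ref{sec:spinning}. The Cayley transform
\[
(z,w)\longmapsto(z',w')=\Big(\frac{1-z}{1+z},\;\frac{w}{1+z}\Big),\qquad(z,w)\in\C\times\C^k,
\]
maps $S^{2k+1}\setminus\{(-1,0)\}$ onto the hypersurface $\{\mathrm{Re}\,z'=|w'|^2\}$ and preserves the complex tangencies. On the hypersurface these form the kernel of $\lambda_{\C^k}-\frac14d\,\mathrm{Im}\,z'$. In the coordinates $w'=q+ip$ and $\zeta=\frac12q\cdot p-\frac14\mathrm{Im}\,z'$ this form is $d\zeta-p\,dq$.

The points of $\Lambda_0$ are $(\kappa e^{2i\theta},\sqrt{2/3}\,e^{-i\theta}\nu)$, where $\kappa=1/\sqrt3$ and $\nu\in S^{k-1}$. So the image of $\Lambda_0$ is the spin of a symmetric knot. After a contact dilation the projection $q+ip$ of this knot is
\[
\Gamma(\theta)=\frac{1+\kappa}{e^{i\theta}+\kappa e^{3i\theta}},\qquad\theta\in\R/2\pi\Z\;.
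\]
This curve is immersed because $3\kappa\neq1$. It satisfies $\Gamma(\theta+\pi)=-\Gamma(\theta)$ and $\Gamma(-\theta)=\overline{\Gamma(\theta)}$. Its modulus $(1+\kappa)/|1+\kappa e^{2i\theta}|$ increases strictly on $[0,\frac\pi2]$, starting from $\Gamma(0)=1$. Hence $\Gamma$ meets $[-1,1]$ only in the end points, for $\theta=0,\pi$, and it does so perpendicularly.

Two distinct parameters $s\pm\beta$ have the same image exactly if
\[
1+\kappa\,e^{2is}(1+2\cos2\beta)=0\;.
\]
Since $1+2\cos2\beta\geq-1$, this means $e^{2is}=-1$ and $\cos2\beta=(\sqrt3-1)/2$. Let $\beta\in(0,\frac\pi2)$ be the solution. Then there are exactly two double points, with parameters $\frac\pi2\pm\beta$ and $-\frac\pi2\pm\beta$. They lie on the imaginary axis, and at each of them the two branches are mirror images in this axis. There the derivative of $|\Gamma|$ is non-zero, and so is
\[
\frac{d}{d\theta}\arg\Gamma=-\frac{2+4\kappa\cos2\theta}{|1+\kappa e^{2i\theta}|^2}=-\frac{2\kappa}{|1+\kappa e^{2i\theta}|^2}\;.
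\]
Thus the double points are transverse.

The arcs $|\theta\mp\frac\pi2|\leq\beta$ are embedded loops which lie outside the circle about the origin through the double points. The two remaining arcs lie inside this circle. They form a simple closed curve, which encloses the origin because it is symmetric. These are the two outer lobes and the boundary of the central region.

\begin{thebibliography}{EEMS13}

\bibitem[Alb08]{Alb08}
P.~Albers, \emph{A Lagrangian Piunikhin-Salamon-Schwarz morphism and two comparison homomorphisms in Floer homology}, Int. Math. Res. Not. (2008), Art. ID rnm134.

\bibitem[ALP94]{ALP94}
M.~Audin, F.~Lalonde, and L.~Polterovich, \emph{Symplectic rigidity: Lagrangian submanifolds}, Holomorphic curves in symplectic geometry, Progr. Math., vol.~117, Birkh\"auser, 1994, 271--321.

\bibitem[Aud88]{Aud88}
M.~Audin, \emph{Fibr\'es normaux d'immersions en dimension double, points doubles d'immersions lagrangiennes et plongements totalement r\'eels}, Comment. Math. Helv. \textbf{63} (1988), 593--623.

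\bibitem[CE12]{CE12}
K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ., vol.~59, 2012.

\bibitem[CM18]{CM18}
K.~Cieliebak and K.~Mohnke, \emph{Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. \textbf{212} (2018), 213--295.

\bibitem[Dam15]{Dam15}
M.~Damian, \emph{On the topology of monotone Lagrangian submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015), 237--252.

\bibitem[DR16]{DR16}
G.~Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. \textbf{14} (2016), 811--901.

\bibitem[DRG23]{DRG23}
G.~Dimitroglou Rizell and R.~Golovko, \emph{Legendrian submanifolds from Bohr--Sommerfeld covers of monotone tori in $\C P^2$}, Comm. Anal. Geom. \textbf{31} (2023).

\bibitem[EEMS13]{EEMS13}
T.~Ekholm, Y.~Eliashberg, E.~Murphy, and I.~Smith, \emph{Constructing exact Lagrangian immersions with few double points}, Geom. Funct. Anal. \textbf{23} (2013), 1772--1803.

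\bibitem[EES05]{EES05}
T.~Ekholm, J.~Etnyre, and M.~Sullivan, \emph{Non-isotopic Legendrian submanifolds in $\R^{2n+1}$}, J. Differential Geom. \textbf{71} (2005), 85--128.

\bibitem[EGH00]{EGH00}
Y.~Eliashberg, A.~Givental, and H.~Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal. (2000), Special Volume, Part II, 560--673.

\bibitem[EMi02]{EM02}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math., vol.~48, Amer. Math. Soc., 2002.

\bibitem[EMu13]{EM13}
Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. \textbf{23} (2013), 1483--1514.

\bibitem[Fuk06]{Fuk06}
K.~Fukaya, \emph{Application of Floer homology of Lagrangian submanifolds to symplectic topology}, Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer, 2006, 231--276.

\bibitem[Gol14]{Gol14}
R.~Golovko, \emph{A note on the front spinning construction}, Bull. Lond. Math. Soc. \textbf{46} (2014), 258--268.

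\bibitem[Gro85]{Gro85}
M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Gro86]{Gro86}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[HL82]{HL82}
R.~Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. \textbf{148} (1982), 47--157.

\bibitem[Iri20]{Iri20}
K.~Irie, \emph{Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. \textbf{13} (2020), 870--938.

\bibitem[Laz00]{Laz00}
L.~Lazzarini, \emph{Existence of a somewhere injective pseudo-holomorphic disc}, Geom. Funct. Anal. \textbf{10} (2000), 829--862.

\bibitem[Li26a]{Li26a}
S.~Li, \emph{The topology of Lagrangian submanifolds via open-closed string topology}, preprint 2026, arXiv:2604.08481.

\bibitem[Li26b]{Li26b}
S.~Li, \emph{Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$}, preprint 2026, arXiv:2611.06574.

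\bibitem[Mir04]{Mir04}
A.~E. Mironov, \emph{New examples of Hamilton-minimal and minimal Lagrangian manifolds in $\C^n$ and $\C P^n$}, Sb. Math. \textbf{195} (2004), 85--96.

\bibitem[Mur12]{Mur12}
E.~Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, preprint 2012, arXiv:1201.2245.

\bibitem[Oh96]{Oh96}
Y.-G. Oh, \emph{Floer cohomology, spectral sequences, and the Maslov class of Lagrangian embeddings}, Int. Math. Res. Not. (1996), no.~7, 305--346.

\bibitem[Pol91]{Pol91}
L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. \textbf{1} (1991), 198--210.

\end{thebibliography}

\end{document}
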